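\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{One well, one phase: absence of phase transitions\\ for unbounded spin systems on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which single-site measures rule out a phase transition in ferromagnets with real-valued spins. When the interaction is written in gradient form, a single-site measure with super-Gaussian tails gives a unique tempered Gibbs measure on every transitive graph and at every temperature if and only if it is unimodal. No convexity, symmetry or smallness is assumed, and the interaction may have infinite range. For every $P(\varphi)$ model whose polynomial has a single local minimum, we also bound the covariance by that of a massive free field and prove a spectral gap.

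These results come from a new one-site uniqueness criterion, which contains Dobrushin's variance condition and can hold when that condition fails by an arbitrarily large factor. Transitivity is essential: uniqueness can fail on a graph with two orbits of vertices. The method also applies on $\Z^d$ to every even convex gradient interaction $W:\R\to\R$. There it gives exponential mixing for all compactly supported unimodal single-site measures, which settles for these interactions a question left open by Mihailescu and Peled.
\end{abstract}

\section{Introduction}

We study ferromagnets with one real spin at each vertex. Given a finite set $\Lambda$, couplings $J_{x,y}\geq 0$ and an inverse temperature $\beta>0$, the model is the probability measure on $\R^\Lambda$ proportional to
\begin{equation}\label{eq:model}
\exp\Big(-\frac{\beta}{2}\sum_{\{x,y\}}J_{x,y}(\varphi_x-\varphi_y)^2\Big)\prod_{x\in\Lambda}\dd\rho(\varphi_x).
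\end{equation}
Throughout, the \emph{single-site measure} $\rho$ is a probability measure on $\R$, other than a Dirac mass, such that
\begin{equation}\label{eq:tails}
\int e^{au^2}\dd\rho(u)<\infty\qquad\text{for every }a>0.
\end{equation}
Expanding the squares gives the equivalent form with interaction $\beta J_{x,y}\varphi_x\varphi_y$, at the price of a Gaussian factor in $\rho$. The main examples are:
\begin{enumerate}
\item[$(i)$] the $P(\varphi)$ models, where $\dd\rho\propto e^{-P(u)}\dd u$ for a polynomial $P$ of even degree at least $4$ with positive leading coefficient (we do not assume that $P$ is an even function);
\item[$(ii)$] interfaces between two hard walls, where $\rho$ lives on an interval and may have an atom at a pinning height;
\item[$(iii)$] discrete spins, such as the Ising and Blume--Capel models in an external field.
\end{enumerate}

Panagiotis and Veitch \cite{PV}, extending work of Lebowitz and Presutti \cite{LP}, recently constructed the maximal and minimal regular Gibbs measures of these models on general graphs. Their motivation was the classification of invariant Gibbs measures on transitive graphs. Such a classification is known for the $\varphi^4$ model on graphs of polynomial growth \cite{GPPS}, through a representation specific to that model. For general even $\rho$ there are now sharpness theorems on both sides of the critical point \cite{PV2,GKPPS}, which rest on the spin-flip symmetry. For a general $\rho$, even the first question of the classification has had only partial answers: when do the maximal and minimal measures coincide?

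The physical picture attaches pure phases to the wells of the potential. Its most basic prediction is that a potential with one well has one phase, whatever the temperature. The known results of this kind need an additional hypothesis. Dobrushin's method \cite{Dob,COPP} requires the one-site conditional laws to depend weakly on the other spins. The Brascamp--Lieb inequality \cite{BL} requires convexity. The Lee--Yang theorem and the GHS inequality cover special even measures tilted by a field \cite{LP,EMN}. Non-convex potentials with a non-degenerate minimum have been treated at low temperature and weak coupling \cite{BJS}. For the free field between two walls, uniqueness and exponential decay go back to \cite{MS,BEF}. Mihailescu and Peled \cite{MP} have recently extended this uniqueness statement to all even convex interactions, and left exponential decay open.

Our main result is that the prediction is correct on all transitive graphs, and that it characterises the absence of phase transitions. Let $V$ be a countably infinite set. We call $(J_{x,y})_{x,y\in V}$ a \emph{transitive interaction} if:
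\begin{enumerate}
\item[\textbf{(J1)}] \textbf{(Ferromagnetism)} $J_{x,y}=J_{y,x}\geq0$, $J_{x,x}=0$ and $0<\sum_yJ_{x,y}<\infty$;
\item[\textbf{(J2)}] \textbf{(Transitivity)} the permutations of $V$ that preserve $J$ act transitively on $V$.
\end{enumerate}
Neither amenability nor unimodularity is required. A Gibbs measure $\nu$ is \emph{tempered} if $\sup_x\nu(\varphi_x^2)<\infty$. All regular Gibbs measures in the sense of \cite{PV} are tempered. Finally, $\rho$ is \emph{unimodal with mode $c$} if, apart from a possible atom at $c$, it has a density that is non-decreasing on $(-\infty,c)$ and non-increasing on $(c,\infty)$. For a $P(\varphi)$ model, this means that $P$ has exactly one local minimum.

\begin{theorem}\label{thm:main}
For a single-site measure $\rho$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\rho$ is unimodal.
\item[(ii)] For every transitive interaction and every $\beta>0$, there is exactly one tempered Gibbs measure.
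\item[(iii)] For the nearest-neighbour interaction on every infinite regular tree and every $\beta>0$, there is exactly one tempered Gibbs measure.
\end{enumerate}
\end{theorem}

In the main examples, a single well also excludes critical points. Set
\[
D=\beta\sum_yJ_{x,y},\qquad \Delta f(x)=\beta\sum_yJ_{x,y}\big(f(y)-f(x)\big),
\]
and let $\Var_x$ denote the conditional variance given all spins other than $\varphi_x$.

\begin{theorem}\label{thm:gap}
Let $\rho$ be unimodal, and either compactly supported or of $P(\varphi)$ type. For every transitive interaction and every $\beta>0$, there is $\mu>0$ such that the tempered Gibbs measure $\nu$ satisfies
\begin{equation}\label{eq:cov}
0\leq\Cov_\nu(\varphi_x,\varphi_y)\leq(\mu-\Delta)^{-1}(x,y)\qquad\text{for all }x,y\in V,
\end{equation}
and, for every $F\in L^2(\nu)$ that depends on finitely many spins,
\begin{equation}\label{eq:gap}
\Var_\nu(F)\leq\Big(1+\frac D\mu\Big)\sum_{x\in V}\nu\big(\Var_x(F)\big).
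\end{equation}
\end{theorem}

By \eqref{eq:cov}, the susceptibility is at most $1/\mu$, and correlations decay exponentially when $J$ has finite range. Inequality \eqref{eq:gap} is a spectral gap for the heat-bath dynamics. For $P(\varphi)$ models it implies one for the Langevin dynamics (Corollary~\ref{cor:langevin}).

Both theorems are derived from a criterion that applies to any $\rho$, including discrete ones. Let $I$ be the convex hull of the support of $\rho$. Given the other spins, $\varphi_x$ has law $\rho^{h_x}$, where
\begin{equation}\label{eq:onesite}
h_x=\frac\beta D\sum_yJ_{x,y}\varphi_y,\qquad \dd\rho^h(u)=\frac{e^{-D(u-h)^2/2}}{Z(h)}\,\dd\rho(u)
\end{equation}
and $Z(h)$ is the normalisation. We write $\langle\cdot\rangle_h$ for integration in $u$ against $\rho^h$, and define
\[
R_c(h)=1-D\big\langle(u-c)(u-h)\big\rangle_h .
\]

\begin{theorem}\label{thm:criterion}
Let $J$ be a transitive interaction, let $\beta>0$ and let $c\in I$.
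\begin{enumerate}
\item[(a)] If $R_c(h)\geq0$ for all $h\in I$, there is exactly one tempered Gibbs measure $\nu$.
\item[(b)] If there is $\delta>0$ such that $R_c(h)\geq\delta\big(1+\langle(u-c)^2\rangle_h\big)$ for all $h\in I$, then \eqref{eq:cov} and \eqref{eq:gap} hold with $\mu=\delta/(1+|c-\nu(\varphi_x)|)$.
\end{enumerate}
\end{theorem}

Dobrushin's condition, in its usual form $D\sup_{h\in I}\Var_{\rho^h}(u)<1$, implies the hypothesis of (b); see Proposition~\ref{prop:dobrushin}. For single-well potentials, the left-hand side of that condition can be arbitrarily large.

Let us describe the idea of the proof. Put $m(h)=\langle u\rangle_h$. In an invariant Gibbs measure all spins have the same mean, so the force $h_x-m(h_x)$ has mean zero; for the Ising model this is Callen's identity \cite{Callen}. If $h-m(h)$ were increasing, the maximal and minimal measures could not both satisfy the identity without being equal. That monotonicity is Dobrushin's condition, and it fails here. We therefore rewrite the identity under the measure in which $\varphi_x$ is \emph{pinned at the bottom $c$ of the well}. Pinning preserves both the stochastic order and the FKG inequality. It also divides the force by an explicit weight, and the quotient turns out to be increasing, with derivative a positive multiple of $R_c$. The mechanism is close in spirit to Ibragimov's theorem \cite{Ibr} that convolution with a log-concave density preserves unimodality. Combined with the FKG inequality, it gives Dobrushin's contraction in an averaged form (Lemma~\ref{lem:contraction}), which is enough for \eqref{eq:cov} and \eqref{eq:gap}.

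Transitivity enters only through the force identity, but it cannot be dropped. Proposition~\ref{prop:biregular} gives a unimodal $\rho$ with several Gibbs measures on a biregular tree. The quadratic form of the interaction, on the other hand, is not essential. Theorem~\ref{thm:convex} treats all even convex $W:\R\to\R$, and for these it proves the exponential decay asked for in \cite{MP}.

Two limitations should be stated. We do not bound the number of phases of a potential with two or more wells. Also, the necessity of unimodality is proved on trees; on a fixed graph such as $\Z^d$ we claim only sufficiency.

\subsection{Paper organisation}
Section~\ref{sec:prelim} fixes the notation and constructs the extremal tempered measures. Theorem~\ref{thm:criterion} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:convex} deals with non-quadratic interactions. Section~\ref{sec:applications} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:gap}, the comparison with Dobrushin's condition, and the example without transitivity.

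\section{Definitions and preliminaries}\label{sec:prelim}

\subsection{Definition of the model}
Let $p(x,y)=\beta J_{x,y}/D$. This is a stochastic matrix, $h_x=\sum_yp(x,y)\varphi_y$, and $\Delta=D(p-\mathrm{Id})$. We work on the space
\[
\Omega=\Big\{\varphi\in I^V:\ \sum_yp(x,y)\varphi_y^2<\infty\text{ for all }x\in V\Big\}.
\]
For finite $\Lambda\subset V$ and $\xi\in\Omega$, let $\nu_\Lambda^\xi$ be the probability measure on $\Omega$ under which $\varphi=\xi$ outside $\Lambda$ and $\varphi|_\Lambda$ has law proportional to \eqref{eq:model}, the sum running over the pairs that meet $\Lambda$. We fix finite sets $\Lambda_n\nearrow V$.

\begin{definition}
A probability measure $\nu$ on $\Omega$ satisfies the DLR equation in $\Lambda$ if $\nu=\int\nu_\Lambda^\xi\,\dd\nu(\xi)$. It is a Gibbs measure if this holds for every finite $\Lambda$. The set of tempered Gibbs measures is denoted by $\mathcal G$.
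\end{definition}

A function on $\Omega$ is called \emph{increasing} if it is measurable and non-decreasing for the pointwise order. We write $\nu\preceq\nu'$ if $\nu(F)\leq\nu'(F)$ for all bounded increasing $F$. By Strassen's theorem \cite{Strassen}, this is equivalent to the existence of a monotone coupling. In particular, two ordered measures that give the same finite mean to every spin are equal. The density in \eqref{eq:model} is log-supermodular jointly in the spins and the boundary condition, so the following standard facts apply \cite{Preston,KR}.

\begin{proposition}\label{prop:fkg}
If $\xi\leq\xi'$, then $\nu_\Lambda^\xi\preceq\nu_\Lambda^{\xi'}$. If $F$ and $G$ are bounded and increasing, then $\nu_\Lambda^\xi(FG)\geq\nu_\Lambda^\xi(F)\,\nu_\Lambda^\xi(G)$.
\end{proposition}

Differentiating \eqref{eq:onesite} gives
\begin{equation}\label{eq:m}
m(h)=h+\frac{Z'(h)}{DZ(h)},\qquad m'(h)=D\Var_{\rho^h}(u)>0.
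\end{equation}

\subsection{The plus and minus measures}
Extremal regular measures are constructed in \cite{PV} under assumptions on the decay of $J$. We need only second moments, and we give a short construction in the tempered class that works for every summable $J$.

By Jensen's inequality, $Z(h)\geq\exp(-Dh^2-D\int u^2\dd\rho)$ and
\[
\exp\big(2D\langle u^2\rangle_h\big)\leq\langle e^{2Du^2}\rangle_h\leq Z(h)^{-1}\int e^{2Du^2}\dd\rho(u).
\]
Hence there is $C_0=C_0(\rho,D)$ such that
\begin{equation}\label{eq:moment}
m(h)^2\leq\langle u^2\rangle_h\leq\tfrac12h^2+C_0\qquad\text{for all }h\in\R.
\end{equation}
Since $h_x^2\leq\sum_yp(x,y)\varphi_y^2$, any $\nu$ that satisfies the DLR equation in $\{x\}$ obeys
\begin{equation}\label{eq:moment2}
\nu(\varphi_x^2)\leq\tfrac12\sum_yp(x,y)\,\nu(\varphi_y^2)+C_0.
\end{equation}
In particular $\sup_x\nu(\varphi_x^2)\leq2C_0$ for every $\nu\in\mathcal G$.

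\begin{lemma}\label{lem:compact}
\begin{enumerate}
\item[(i)] Let $K\geq2C_0$, and let $\xi$ be a random element of $\Omega$ with $\mathbb E[\xi_y^2]\leq K$ for all $y$. Then $\mathbb E[\nu_\Lambda^\xi(\varphi_x^2)]\leq K$ for all finite $\Lambda$ and all $x$.
\item[(ii)] Suppose that $\nu_n$ satisfies the DLR equation in $\Lambda_n$ and that $\sup_{n,x}\nu_n(\varphi_x^2)<\infty$. Then a subsequence converges weakly to an element of $\mathcal G$, and the mean of each spin converges along it.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $\xi$, the second moments under $\nu_\Lambda^\xi$ are finite, and \eqref{eq:moment2} gives
\[
\max_{x\in\Lambda}\nu_\Lambda^\xi(\varphi_x^2)\leq2C_0+\sum_{x\in\Lambda}\sum_{y\notin\Lambda}p(x,y)\xi_y^2 .
\]
So $M=\max_{x\in\Lambda}\mathbb E[\nu_\Lambda^\xi(\varphi_x^2)]$ is finite. Averaging \eqref{eq:moment2} gives $M\leq\frac12\max\{M,K\}+C_0$, which proves (i).

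In (ii), the moment bound gives tightness and uniform integrability of each spin, and it passes to any limit point. Let $F$ be bounded, continuous and local. Then $\nu_\Lambda^\xi(F)$ is a bounded continuous function of finitely many coordinates of $\xi$ and of the series $\sum_{y\notin\Lambda}p(x,y)\xi_y$, $x\in\Lambda$. These series converge in $L^2(\nu_n)$ uniformly in $n$, and also in $L^2$ of the limit. The DLR equation in $\Lambda$ therefore passes to the limit.
\end{proof}

\begin{proposition}\label{prop:plus}
There are $\nu^-,\nu^+\in\mathcal G$ with $\nu^-\preceq\nu\preceq\nu^+$ for every $\nu\in\mathcal G$. They are invariant under all permutations that preserve $J$, and for every bounded measurable $F$,
\begin{equation}\label{eq:martingale}
\lim_{n\to\infty}\nu_{\Lambda_n}^\xi(F)=\nu^\pm(F)\qquad\text{for $\nu^\pm$-almost every }\xi.
\end{equation}
\end{proposition}

\begin{proof}
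Lemma~\ref{lem:compact} with a constant $\xi$ shows that $\mathcal G\neq\emptyset$. Given $\nu,\nu'\in\mathcal G$, sample $\xi\sim\nu$ and $\xi'\sim\nu'$. The measures $\mathbb E[\nu_{\Lambda_n}^{\xi\vee\xi'}]$ dominate both $\nu$ and $\nu'$, and by Lemma~\ref{lem:compact} they have a limit point in $\mathcal G$. So any two elements of $\mathcal G$ have an upper bound in $\mathcal G$.

Fix summable weights $a_x>0$. By Lemma~\ref{lem:compact}(ii), the functional $\nu\mapsto\sum_xa_x\nu(\varphi_x)$ attains its maximum on $\mathcal G$ at some $\nu^+$. For $\nu\in\mathcal G$, an upper bound of $\nu$ and $\nu^+$ has the same means as $\nu^+$, so it equals $\nu^+$. Thus $\nu^+$ is the greatest element of $\mathcal G$, and in particular it is invariant.

Suppose that $A$ is a tail event with $0<\nu^+(A)<1$. Then $\nu^+(\cdot\mid A)$ and $\nu^+(\cdot\mid A^c)$ belong to $\mathcal G$, are dominated by $\nu^+$, and average to $\nu^+$. Both must then equal $\nu^+$, which is absurd. So $\nu^+$ is tail trivial, and \eqref{eq:martingale} follows from the backward martingale theorem. The argument for $\nu^-$ is symmetric.
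\end{proof}

By \eqref{eq:martingale} and truncation, $\nu^\pm$ satisfy the FKG inequality for square-integrable increasing functions.

\subsection{Unimodal measures}
We use two classical facts; see \cite[Chapter~1]{DJ}. Let $U_z$ be the uniform law on the segment joining $c$ and $z$, with $U_c=\delta_c$.

\begin{theorem}\label{thm:khinchin}
\begin{enumerate}
\item[(i)] (Khinchin) If $\rho$ is unimodal with mode $c$, then $c\in I$ and $\rho=\int U_z\,\dd\kappa(z)$ for a probability measure $\kappa$ on $I$.
\item[(ii)] A probability measure that is a weak limit of unimodal ones is unimodal.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:proof}

Fix $c\in I$. The weight that pins a spin at $c$ is
\[
w(h)=\frac{e^{-D(c-h)^2/2}}{Z(h)}.
\]
We begin with a one-site computation.

\begin{lemma}\label{lem:derivative}
The function $w$ is positive and bounded on $I$. For every $s\in\R$,
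\begin{equation}\label{eq:derivative}
\frac{\dd}{\dd h}\,\frac{h-m(h)}{w(h)}=\frac{R_c(h)}{w(h)},\qquad
\frac{\dd}{\dd h}\,\frac{m(h)-s}{w(h)}=\frac{D\langle(u-c)(u-s)\rangle_h}{w(h)}.
\end{equation}
\end{lemma}

\begin{proof}
For any function $g$ of polynomial growth,
\[
\frac{\langle g\rangle_h}{w(h)}=\int g(u)\exp\Big(D(u-c)(h-c)-\frac D2(u-c)^2\Big)\dd\rho(u).
\]
Taking $g=h-u$ and $g=u-s$ and differentiating in $h$ gives \eqref{eq:derivative}. If $h\in I$ and $h>c$, then $\rho((c,\infty))>0$, and the choice $g=1$ gives
\[
\frac1{w(h)}\geq\int_{(c,\infty)}e^{-D(u-c)^2/2}\dd\rho(u)>0.
\]
The case $h<c$ is symmetric.
\end{proof}

Fix $x\in V$. On functions $F$ that do not depend on $\varphi_x$, define the \emph{pinned measures}
\[
\pi^\pm(F)=\frac{\nu^\pm\big(w(h_x)F\big)}{\nu^\pm\big(w(h_x)\big)}.
\]
Although $w$ need not be monotone, these measures keep the order structure of $\nu^\pm$.

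\begin{lemma}\label{lem:pinned}
Let $F$ and $G$ be bounded increasing functions that do not depend on $\varphi_x$. Then $\pi^-(F)\leq\pi^+(F)$ and $\pi^+(FG)\geq\pi^+(F)\,\pi^+(G)$.
\end{lemma}

\begin{proof}
Let $\Lambda\ni x$ be finite. For $u\in\R$,
\[
\beta\sum_yJ_{x,y}(u-\varphi_y)^2=D(u-h_x)^2+D\Big(\sum_yp(x,y)\varphi_y^2-h_x^2\Big).
\]
Integrating \eqref{eq:model} over $\varphi_x$ and multiplying by $w(h_x)$ therefore has the same effect as setting $\varphi_x=c$. Let $\xi^c$ be $\xi$ with its value at $x$ replaced by $c$. We obtain
\[
\frac{\nu_\Lambda^\xi\big(w(h_x)F\big)}{\nu_\Lambda^\xi\big(w(h_x)\big)}=\nu_{\Lambda\setminus\{x\}}^{\xi^c}(F).
\]
By Proposition~\ref{prop:fkg}, the measure on the right is increasing in $\xi$ and satisfies the FKG inequality. Take $\Lambda=\Lambda_n$ and $\xi=\xi^\pm$, where $\xi^-\leq\xi^+$ is a monotone coupling of $\nu^-$ and $\nu^+$. By \eqref{eq:martingale}, the left-hand side converges almost surely to $\pi^\pm(F)$. The same holds for $G$ and $FG$, and both claims follow.
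\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}(a)]
Let $\Phi(h)=(h-m(h))/w(h)$. By Lemma~\ref{lem:derivative}, $\Phi$ is non-decreasing on $I$. It is in fact strictly increasing there. Otherwise, being real-analytic, it would equal a constant $k$ on all of $\R$. By \eqref{eq:m}, we would then have $Z'(h)=-Dk\,e^{-D(c-h)^2/2}$, so $Z$ would be monotone. This is impossible, since $Z$ is positive and tends to $0$ at $\pm\infty$.

By invariance and (J2), $\nu^\pm(\varphi_y)$ does not depend on $y$. Together with the DLR equation, this gives the force identity
\begin{equation}\label{eq:force}
\nu^\pm(h_x)=\nu^\pm(\varphi_x)=\nu^\pm\big(m(h_x)\big).
\end{equation}
Equivalently, $\Phi(h_x)$ is integrable under $\pi^\pm$ and
\[
\pi^-\big(\Phi(h_x)\big)=0=\pi^+\big(\Phi(h_x)\big).
\]
By Lemma~\ref{lem:pinned}, the laws of $h_x$ under $\pi^-$ and $\pi^+$ are stochastically ordered. As $\Phi$ is strictly increasing, they are equal. Reweighting by $1/w$ and normalising, we find that $h_x$ has the same law under $\nu^-$ and $\nu^+$. By \eqref{eq:force}, $\nu^-(\varphi_x)=\nu^+(\varphi_x)$. This holds for every $x$, so $\nu^-=\nu^+$, and $\mathcal G$ has one element by Proposition~\ref{prop:plus}.
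\end{proof}

For the rest of the section we assume the hypothesis of (b). Let $\nu$ be the tempered Gibbs measure, and set
\[
s=\nu(\varphi_x),\qquad\mu=\frac\delta{1+|c-s|},\qquad\theta=\frac D{D+\mu}<1.
\]
Since $(u-c)(u-s)\leq(1+|c-s|)(1+(u-c)^2)$, we have
\begin{equation}\label{eq:strict}
R_c(h)\geq\mu\,\langle(u-c)(u-s)\rangle_h\qquad\text{for all }h\in I.
\end{equation}
Write $E_xF(\xi)=\nu_{\{x\}}^\xi(F)$. This operator is an orthogonal projection in $L^2(\nu)$, and it preserves bounded increasing functions. The next lemma says that, when tested against increasing functions, $m$ behaves like a contraction with ratio $\theta$, however large its derivative is.

\begin{lemma}\label{lem:contraction}
For every $x\in V$ and every increasing $F\in L^2(\nu)$,
\[
\Cov_\nu\big(m(h_x),F\big)\leq\theta\sum_yp(x,y)\Cov_\nu(\varphi_y,F).
\]
\end{lemma}

\begin{proof}
Let $g(h)=D(h-m(h))-\mu(m(h)-s)$. By \eqref{eq:moment} and \eqref{eq:force}, $g(h_x)$ belongs to $L^2(\nu)$ and has mean zero. The claim is thus equivalent to $\nu(g(h_x)F)\geq0$. By truncation we may assume that $F$ is bounded. Replacing $F$ by $E_xF$, we may also assume that it does not depend on $\varphi_x$.

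By \eqref{eq:derivative} and \eqref{eq:strict}, $g/w$ is non-decreasing on $I$. So $G=g(h_x)/w(h_x)$ is increasing. It is $\pi^+$-integrable with $\pi^+(G)=0$. Applying Lemma~\ref{lem:pinned} to truncations of $G$ gives $\pi^+(GF)\geq0$, which is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}(b)]
We first prove \eqref{eq:cov}. Let $\Gamma(x,y)=\Cov_\nu(\varphi_x,\varphi_y)$. This matrix is bounded, and it is non-negative by the FKG inequality. For $y\neq x$, Lemma~\ref{lem:contraction} gives
\[
\Gamma(x,y)=\Cov_\nu(m(h_x),\varphi_y)\leq\theta\,(p\Gamma)(x,y).
\]
For the diagonal, integrate \eqref{eq:strict} at $h=h_x$ against $\nu$. Since $\varphi_x-h_x$ and $\varphi_x-s$ are centred, this gives
\[
1-D\big(\Gamma(x,x)-(p\Gamma)(x,x)\big)\geq\mu\,\Gamma(x,x).
\]
Together, these say that $\Gamma\leq(D+\mu)^{-1}\mathrm{Id}+\theta p\Gamma$ entrywise. Iterating, we get
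\[
\Gamma\leq\frac1{D+\mu}\sum_{k\geq0}\theta^kp^k=(\mu-\Delta)^{-1}.
\]

For \eqref{eq:gap}, we use the familiar principle that the relaxation of an attractive dynamics is controlled by single spins; see \cite{Holley}. Let
\[
\mathcal L_n=\sum_{x\in\Lambda_n}(E_x-\mathrm{Id}),\qquad Q_t^n=e^{t\mathcal L_n}=e^{-t|\Lambda_n|}\sum_{k\geq0}\frac{t^k}{k!}\Big(\sum_{x\in\Lambda_n}E_x\Big)^k.
\]
The operator $\mathcal L_n$ is bounded, self-adjoint and non-positive on $L^2(\nu)$, and $Q_t^n$ preserves bounded increasing functions.

Let $F$ be bounded and increasing, and put $v_t^n(x)=\Cov_\nu(\varphi_x,Q_t^nF)$. Then $0\leq v_t^n(x)\leq K$, where $K=\sqrt{2C_0}\,\|F\|_\infty$. For $x\in\Lambda_n$ we have $\mathcal L_n\varphi_x=m(h_x)-\varphi_x$. By self-adjointness and Lemma~\ref{lem:contraction}, $\partial_tv_t^n(x)\leq\theta(pv_t^n)(x)-v_t^n(x)$, and so
\[
v_t^n(x)\leq Ke^{-t}+\theta\int_0^te^{-(t-r)}(pv_r^n)(x)\,\dd r.
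\]
By Fatou's lemma, $\bar v_t=\sup_x\limsup_nv_t^n(x)$ satisfies $\bar v_t\leq Ke^{-t}+\theta\int_0^te^{-(t-r)}\bar v_r\,\dd r$. Gronwall's lemma then gives $\bar v_t\leq Ke^{-(1-\theta)t}$.

Suppose in addition that $F$ depends only on the spins in a finite set $S$ and is $L$-Lipschitz in each of them. Then $L\sum_{x\in S}\varphi_x-F$ is increasing, and the FKG inequality gives $\Cov_\nu(F,Q_t^nF)\leq L\sum_{x\in S}v_t^n(x)$. Hence, for a finite constant $C_F$,
\begin{equation}\label{eq:relax}
\limsup_{n\to\infty}\Cov_\nu(F,Q_t^nF)\leq C_F\,e^{-(1-\theta)t}\qquad\text{for all }t\geq0.
\end{equation}

Now let $F$ be any Lipschitz function of the truncated spins $(\varphi_x\wedge N)\vee(-N)$, $x\in S$. Adding and subtracting a large multiple of their sum writes $F$ as a difference of two functions of the previous kind. Since $F\mapsto\Cov_\nu(F,Q_t^nF)$ is a non-negative quadratic form, \eqref{eq:relax} holds for $F$ too.

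Let $\sigma_n$ be the spectral measure of $F-\nu(F)$ for $-\mathcal L_n$. Its total mass is $\Var_\nu(F)$, and its first moment is $\sum_x\nu(\Var_xF)$ as soon as $\Lambda_n\supset S$. For $0<\lambda<1-\theta$, \eqref{eq:relax} gives
\[
\limsup_n\sigma_n([0,\lambda])\leq\inf_{t\geq0}C_F\,e^{\lambda t-(1-\theta)t}=0.
\]
It follows that $\sum_x\nu(\Var_xF)\geq(1-\theta)\Var_\nu(F)$, which is \eqref{eq:gap}. Functions of this form are dense among the square-integrable functions of $\varphi|_S$. Both sides of \eqref{eq:gap} are continuous on that space, so the proof is complete.
\end{proof}

\section{Uniqueness for related models}\label{sec:convex}

In this section $V=\Z^d$, and the Hamiltonian is $\sum_{\{x,y\}}W(\varphi_x-\varphi_y)$, summed over nearest-neighbour edges. The function $W:\R\to\R$ is even and convex, and the inverse temperature is absorbed in it. We assume that $\rho$ has compact support and take $\Omega=I^{\Z^d}$.

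Proposition~\ref{prop:fkg} still holds. Let $\nu_\Lambda^+$ and $\nu_\Lambda^-$ denote the measures with boundary values $\max I$ and $\min I$. As usual, they converge to translation invariant Gibbs measures $\nu^\pm$, between which all Gibbs measures lie.

\begin{theorem}\label{thm:convex}
Let $d\geq1$, let $W:\R\to\R$ be even and convex, and let $\rho$ be unimodal with compact support. Then there is a unique Gibbs measure $\nu$. Moreover, there are $a,C>0$ such that
\[
|\nu_\Lambda^\xi(F)-\nu(F)|\leq C\,\|F\|_\infty\,|S|\,e^{-a\operatorname{dist}(S,\Lambda^c)}
\]
for all finite $S\subset\Lambda$, all $\xi\in\Omega$, and all bounded measurable functions $F$ of $\varphi|_S$.
\end{theorem}

Neither smoothness nor strict convexity of $W$ is needed. For $\rho$ uniform on an interval, uniqueness is due to \cite{MP}.

\begin{proof}
Let $W'$ be the average of the left and right derivatives of $W$. It is odd, non-decreasing and bounded on compact sets. Let $c$ be a mode of $\rho$, let $\kappa$ be given by Theorem~\ref{thm:khinchin}, and put $s=\nu^-(\varphi_0)$.

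\emph{Step 1: the one-site inequality.} For the values $\eta=(\eta_y)_{y\sim x}$ of the spins adjacent to a site $x$, set
\[
T(u,\eta)=\exp\Big(\sum_{y\sim x}\big[W(c-\eta_y)-W(u-\eta_y)\big]\Big),\qquad\frac1{w(\eta)}=\int T(u,\eta)\,\dd\rho(u).
\]
The conditional law of $\varphi_x$ is $w(\eta)T(u,\eta)\,\dd\rho(u)$. Let $m(\eta)$ be its mean, and let $f(\eta)$ be the conditional mean of $\sum_{y\sim x}W'(\varphi_y-\varphi_x)$. For almost every $u$, we have $\partial_uT=\sum_yW'(\eta_y-u)\,T$. Integrating against each $U_z$ gives
\[
\Phi(\eta):=\frac{f(\eta)}{w(\eta)}=\int\frac{T(z,\eta)-1}{z-c}\,\dd\kappa(z),
\]
where the integrand at $z=c$ stands for $\sum_yW'(\eta_y-c)$. We also put
\[
\Psi(\eta):=\frac{m(\eta)-s}{w(\eta)}=\int(u-s)\,T(u,\eta)\,\dd\rho(u).
\]

Let $\eta\leq\eta'$ and $r(u)=\log T(u,\eta')-\log T(u,\eta)$. By convexity of $W$, the function $r$ is non-decreasing, and $r(c)=0$. Choose $A$ such that $A^{-1}\leq T\leq A$ on $I^{1+2d}$. Then $T(u,\eta')-T(u,\eta)$ has the sign of $r(u)$, and its modulus lies between $A^{-1}|r(u)|$ and $A|r(u)|$. Writing $|I|$ for the length of $I$, we obtain
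\[
\Phi(\eta')-\Phi(\eta)\geq\frac1{A|I|}\int|r|\,\dd\kappa,\qquad
|\Psi(\eta')-\Psi(\eta)|\leq A|I|\int|r|\,\dd\rho\leq A|I|\int|r|\,\dd\kappa.
\]
The last inequality holds because $|r(u)|\leq|r(z)|$ for $u$ between $c$ and $z$. Thus $\Phi-\mu\Psi$ is increasing for $\mu=(A|I|)^{-2}$.

\emph{Step 2: comparison of pinned measures.} Changing one boundary spin by $\varepsilon$ changes the Hamiltonian by at most a constant times $\varepsilon$. So there is $L=L(d,W,I)$ such that, for every finite $S$ and every bounded function $F$ of $\varphi|_S$,
\begin{equation}\label{eq:lipschitz}
|\nu_S^\xi(F)-\nu_S^{\xi'}(F)|\leq L\|F\|_\infty\sum_{z\in\partial S}|\xi_z-\xi'_z|,
\end{equation}
where $\partial S$ is the exterior boundary of $S$. In particular $\nu_\Lambda^-(F)\to\nu^-(F)$ for all bounded local $F$, continuous or not.

Let $g=f-\mu(m-s)$, viewed as a function of the neighbours of $x$. Since $W'$ is odd and $\nu^-$ is translation invariant, the contributions of opposite neighbours to $\nu^-(f)$ cancel. Hence $\nu^-(f)=\nu^-(g)=0$.

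As in Lemma~\ref{lem:pinned}, reweighting by $w$ amounts to fixing $\varphi_x=c$. For $x\in\Lambda\subset\Lambda'$, the pinned version of $\nu_\Lambda^+$ dominates the pinned version of $\nu_{\Lambda'}^-$. As $g/w$ is increasing, letting $\Lambda'\nearrow\Z^d$ gives
\[
\frac{\nu_\Lambda^+(g)}{\nu_\Lambda^+(w)}\geq\frac{\nu^-(g)}{\nu^-(w)}=0.
\]
Define $v(x)=\nu_\Lambda^+(\varphi_x)-s\geq0$ and $j(x,y)=(\nu_\Lambda^+-\nu^-)\big(W'(\varphi_y-\varphi_x)\big)$. We have shown that
\begin{equation}\label{eq:flux}
\mu\,v(x)\leq\sum_{y\sim x}j(x,y)\qquad\text{for all }x\in\Lambda.
\end{equation}

\emph{Step 3: summation.} Take $\Lambda=B_n=[-n,n]^d\cap\Z^d$. The function $j$ is antisymmetric. For adjacent $x,y\in\Lambda$, apply \eqref{eq:lipschitz} with $S=\{x,y\}$ under a monotone coupling of $\nu^-$ and $\nu_\Lambda^+$. This bounds $|j(x,y)|$ by a constant times $\sum_{z\in\partial\{x,y\}}v(z)$.

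Put $M_k=\sum_{x\in B_k}v(x)$. When \eqref{eq:flux} is summed over $B_k$, only the edges leaving $B_k$ remain. Hence, for a constant $C_1$ and all $2\leq k\leq n-2$,
\[
\mu M_{k-2}\leq\mu M_k\leq C_1(M_{k+2}-M_{k-2}).
\]
It follows that
\[
\nu_{B_n}^+(\varphi_0)-\nu^-(\varphi_0)=M_0\leq\Big(\frac{C_1}{C_1+\mu}\Big)^{\lfloor n/4\rfloor}|I|\,|B_n|.
\]
Letting $n\to\infty$ gives $\nu^+=\nu^-=:\nu$. The same argument applied to $-\varphi$ bounds $\nu(\varphi_0)-\nu_{B_n}^-(\varphi_0)$. By monotonicity in the volume, $\nu_\Lambda^+(\varphi_z)-\nu_\Lambda^-(\varphi_z)$ therefore decays exponentially in $\operatorname{dist}(z,\Lambda^c)$.

Finally, both $\nu_\Lambda^\xi$ and $\nu$ lie between $\nu_\Lambda^-$ and $\nu_\Lambda^+$. Couple each of them monotonically with $\nu_\Lambda^+$ and use \eqref{eq:lipschitz}. This gives
\[
|\nu_\Lambda^\xi(F)-\nu(F)|\leq2L\|F\|_\infty\sum_{z\in\partial S}\big(\nu_\Lambda^+(\varphi_z)-\nu_\Lambda^-(\varphi_z)\big),
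\]
and the theorem follows.
\end{proof}

\section{Corollaries and applications}\label{sec:applications}

We return to the quadratic interaction \eqref{eq:model}.

\subsection{Results for single-well potentials}

\begin{proposition}\label{prop:unimodal}
Let $\rho$ be unimodal with mode $c$, and let $D>0$. Then $R_c(h)>0$ for all $h\in\R$. If in addition $\rho$ is compactly supported or of $P(\varphi)$ type, the hypothesis of Theorem~\ref{thm:criterion}(b) holds.
\end{proposition}

\begin{proof}
Let $g(u)=e^{-D(u-h)^2/2}$. The derivative of $(u-c)g(u)$ is $\big(1-D(u-c)(u-h)\big)g(u)$. Its average under $U_z$ is $g(z)$, also when $z=c$. By Theorem~\ref{thm:khinchin}(i),
\[
R_c(h)=\frac1{Z(h)}\int e^{-D(z-h)^2/2}\,\dd\kappa(z)>0.
\]
The ratio $R_c(h)/(1+\langle(u-c)^2\rangle_h)$ is thus positive and continuous. This settles the case of compact $I$.

If $\dd\rho\propto e^{-P(u)}\dd u$, integration by parts gives
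\[
R_c(h)=\langle(u-c)P'(u)\rangle_h\geq\langle(u-c)^2\rangle_h-C
\]
for a constant $C=C(P)$, because $P$ has degree at least $4$. Since $\rho$ has full support, $|m(h)|\to\infty$ as $|h|\to\infty$. So the lower limit of the ratio as $|h|\to\infty$ is at least $1$, and its infimum over $\R$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Combine Proposition~\ref{prop:unimodal} with Theorem~\ref{thm:criterion}.
\end{proof}

\begin{corollary}\label{cor:langevin}
Consider a $P(\varphi)$ model in which $P$ has a single local minimum, with any transitive interaction and any $\beta>0$. There is $C<\infty$ such that every bounded smooth local function $F$ satisfies
\[
\Var_\nu(F)\leq C\sum_x\nu\big(|\partial_{\varphi_x}F|^2\big).
\]
\end{corollary}

\begin{proof}
The polynomial $P$ is the sum of a convex function and a bounded one. By the Brascamp--Lieb inequality \cite{BL} and the stability of Poincar\'e inequalities under bounded perturbations of the potential, the measures $\rho^h$ satisfy a Poincar\'e inequality with a constant independent of $h$. Apply it to each term of \eqref{eq:gap}.
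\end{proof}

\subsection{Comparison with Dobrushin's condition}

\begin{proposition}\label{prop:dobrushin}
If $\alpha:=D\sup_{h\in I}\Var_{\rho^h}(u)<1$, then the hypothesis of Theorem~\ref{thm:criterion}(b) holds for some $c\in I$.
\end{proposition}

\begin{proof}
By \eqref{eq:m}, $m$ is an increasing contraction of $I$ with ratio $\alpha$. Let $c$ be its fixed point. Then $m(h)-c$ and $h-m(h)$ have the same sign, and $|h-m(h)|\geq(1-\alpha)|m(h)-c|$. Therefore
\[
R_c(h)=1-D\Var_{\rho^h}(u)+D(m(h)-c)(h-m(h))\geq(1-\alpha)\big(1+D(m(h)-c)^2\big).
\]
It remains to note that $\langle(u-c)^2\rangle_h\leq D^{-1}+(m(h)-c)^2$.
\end{proof}

\begin{remark}
The converse is far from true. Let $P$ have a single local minimum and satisfy $\min P''<-D$, and replace $(P,\beta)$ by $(\lambda P,\lambda\beta)$. As $\lambda\to\infty$, the map $m$ converges to a function with a jump, so $\alpha=\sup m'\to\infty$. Theorem~\ref{thm:gap} nevertheless applies for every $\lambda$.

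The criterion also goes beyond $\alpha<1$ for discrete spins. For the Ising measure $\rho\propto e^b\delta_1+e^{-b}\delta_{-1}$, one finds $R_1(h)=1-y/(1+e^{y-2(D-b)})$ with $y=2D(1+h)$. Since $e^{y-2}\geq y-1$, this is non-negative whenever $b\geq D-1$. By contrast, $\alpha=D$ for all $|b|\leq D$.
\end{remark}

\subsection{Results for trees}

It remains to show that unimodality and transitivity are needed. We use the fact that a metastable state becomes a Gibbs measure on a tree of large degree; compare \cite{JS} for the Ising model in a field.

Let $\mathbb T_{k,r}$ be the tree whose degrees alternate between $k$ and $rk$, with $J_{x,y}=1$ on its edges and $\beta=D/k$. The total coupling at a vertex is $D_1=D$ or $D_2=rD$. Let $m_1$ and $m_2$ be the corresponding maps $m$. The proof of Lemma~\ref{lem:compact} uses only \eqref{eq:moment} at each vertex, so the lemma holds on $\mathbb T_{k,r}$ as well.

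\begin{lemma}\label{lem:tree}
Fix $D>0$ and an integer $r\geq1$. Suppose that $g=m_1\circ m_2$ satisfies $g(a)<a<b<g(b)$ for some $a,b\in\R$. Then, for all large $k$, the model on $\mathbb T_{k,r}$ has at least two tempered Gibbs measures.
\end{lemma}

\begin{proof}
As $g$ takes values in $I$, we have $a,b\in I$. By \eqref{eq:moment}, there is $B>\max\{|a|,|b|\}$ with $|g(\pm B)|<B$. The increasing map $g$ then sends each of $[-B,a]$ and $[b,B]$ into its own interior. Let $K$ be a compact interval whose interior contains $[-B,B]$ and $m_2([-B,B])$. Choose $M$ such that $M-1$ bounds $e^{s^2}$ and $\langle e^{u^2}\rangle_s$ for all $s\in K$ and both values $D_i$.

Let $\mathcal P$ be the set of probability measures $\lambda$ on $\R$ with mean $s(\lambda)\in K$ and $\int e^{t^2}\dd\lambda(t)\leq M$. These measures are uniformly sub-Gaussian: there is $\sigma=\sigma(M)$ such that
\begin{equation}\label{eq:subgaussian}
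e^{qs(\lambda)}\leq\int e^{qt}\dd\lambda(t)\leq e^{qs(\lambda)+\sigma q^2}\qquad\text{for all }q\in\R,\ \lambda\in\mathcal P.
\end{equation}

Root the tree at a vertex $o$ of degree $k$, and fix the spins at depth $2n$ to the value $b$. Expand the squares in \eqref{eq:model} and integrate level by level. The law of $\varphi_o$ is then $\lambda_0$, where $\lambda_{2n}=\delta_b$ and
\[
\dd\lambda_j(u)\propto e^{-D_iu^2/2}\Big(\int e^{\beta ut}\dd\lambda_{j+1}(t)\Big)^{N_j}\dd\rho(u).
\]
Here $i=1$ for even $j$ and $i=2$ for odd $j$, and $N_j$ is the number of children of a vertex at depth $j$. In particular $D_i-\beta\leq\beta N_j\leq D_i$.

Suppose that $\lambda_{j+1}\in\mathcal P$ has mean $s$. By \eqref{eq:subgaussian},
\[
\dd\lambda_j(u)\propto e^{-D_i(u-s)^2/2+\mathcal E(u)}\dd\rho(u),\qquad|\mathcal E(u)|\leq\beta\big(|s||u|+\sigma D_iu^2\big).
\]
As $k\to\infty$ we have $\beta\to0$. By \eqref{eq:tails} and dominated convergence,
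\[
s(\lambda_j)=m_i(s)+o(1),\qquad\int e^{u^2}\dd\lambda_j(u)\leq M-1+o(1),
\]
uniformly over $\lambda_{j+1}\in\mathcal P$. So for $k$ large, independently of $n$, downward induction shows that $\lambda_j\in\mathcal P$ for all $j$ and that $s(\lambda_j)\in[b,B]$ for even $j$.

By Lemma~\ref{lem:compact}, letting $n\to\infty$ along a subsequence produces a tempered Gibbs measure in which $\varphi_o$ has mean at least $b$. The boundary value $a$ produces one in which it has mean at most $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition~\ref{prop:unimodal} and Theorem~\ref{thm:criterion}(a) show that (i) implies (ii), and (ii) clearly implies (iii).

Suppose that $\rho$ is not unimodal. Up to normalisation, $Z(h)\,\dd h$ is the convolution of $\rho$ with a centred Gaussian law of variance $1/D$. It converges weakly to $\rho$ as $D\to\infty$. By Theorem~\ref{thm:khinchin}(ii), it fails to be unimodal for some $D$. For that $D$, there are $a<b$ with $Z'(a)<0<Z'(b)$. By \eqref{eq:m}, we have $m(a)<a<b<m(b)$. Since $m$ is increasing, the same inequalities hold for $m\circ m$. Lemma~\ref{lem:tree} with $r=1$ now shows that (iii) fails.
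\end{proof}

\begin{proposition}\label{prop:biregular}
There are a compactly supported unimodal measure $\rho$, a biregular tree and $\beta>0$ for which the nearest-neighbour model has at least two Gibbs measures.
\end{proposition}

\begin{proof}
Take $D=1$. Let $\gamma_i$ be the centred Gaussian density of variance $1/D_i$, and put
\[
q(h)=\frac{\gamma_1(h)}{D_1}+\frac{\gamma_2(h)}{D_2}=\frac1{\sqrt{2\pi}}\Big(e^{-h^2/2}+r^{-1/2}e^{-rh^2/2}\Big).
\]
As $r\to\infty$, the logarithmic derivative of $q(h+\frac12)/q(h)$ at $h=r^{-1/2}$ tends to $e^{-1/2}-\frac12>0$. So for a large integer $r$, there are $a<b$ and $t>0$ such that
\begin{equation}\label{eq:ratio}
\frac{q(a+\frac12)}{q(a)}<t<\frac{q(b+\frac12)}{q(b)}.
\end{equation}
Let $v$ equal $0$ on $(-\infty,-\frac12)$, $1$ on $[-\frac12,0)$ and $1-t$ on $[0,\infty)$. Let $\rho$ have density proportional to $1+\varepsilon v$ on $[-N,N]$, where $0<\varepsilon<1/t$ and $N\geq1$. This measure is unimodal.

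As $N\to\infty$, the maps $m_i$ converge locally uniformly. By \eqref{eq:m}, their limits are
\[
h+\frac\varepsilon{D_i}\cdot\frac{\gamma_i(h+\frac12)-t\gamma_i(h)}{1+\varepsilon\,(v*\gamma_i)(h)}.
\]
The composition of these two limits is $h+\varepsilon\big(q(h+\frac12)-t\,q(h)\big)+O(\varepsilon^2)$. By \eqref{eq:ratio}, the hypothesis of Lemma~\ref{lem:tree} holds if we first take $\varepsilon$ small and then $N$ large.
\end{proof}

\end{document}
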